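# A uniform bound for the second Betti number of hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact hyperkähler manifold of dimension $2n$ with a Lagrangian fibration over $\mathbb P^n$ satisfies $b_2\le\min(7n+15,\,78)$. With the recent theorems on the SYZ conjecture and on the base of a Lagrangian fibration, this gives $b_2\le 78$ for every compact hyperkähler manifold, in every dimension.

## 1. Introduction

A hyperkähler manifold is a simply connected compact Kähler manifold $X$ whose holomorphic 2-forms are spanned by a symplectic form. Write $\dim X=2n$. The known examples have $b_2\in\{7,8,22,23,24\}$, and bounding $b_2$ is a central problem of the subject. The best previous results are:

* $b_2\le 23$ for $n=2$ (Guan [Gu]) and for $n=3$ (Fu–Wang–Wang–Zheng [FWWZ]).
* $b_2\le 8n+13$ for $n\ge5$ and $b_2\le46$ for $n=4$ (Fu–Wang–Zheng [FWZ], who also announce $b_2\le24$ for $n=4$).

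As far as I know, no bound independent of $n$ was known. The conjectural bound of Kim and Laza [KL] also grows with $n$.

**Theorem 1.** *Let $X$ be a hyperkähler manifold of dimension $2n$ with a Lagrangian fibration $X\to\mathbb P^n$. Then*
$$b_2(X)\le\min(7n+15,\ 78).$$

If $b_2\ge5$, then $X$ deforms to a manifold with a nontrivial nef isotropic line bundle. This bundle defines a Lagrangian fibration by Engel–Mauri [EM], and the base is $\mathbb P^n$ by [OA]; see [FWZ, Proposition 2.1]. These two preprints, on which [FWZ] also relies, are used only for the following corollary.

**Corollary 2.** *Every hyperkähler manifold of dimension $2n$ has $b_2\le\min(7n+15,\,78)$.*

This improves the bound $8n+13$ for every $n\geq 5$. I do not claim that 78 is optimal.

**Method.** We start from Sawon's idea [Saw] of deforming to a very general Lagrangian fibration, where the absence of extra Hodge classes constrains the fibres in codimension one. The transcendental Hodge structure $T$ then has dimension $b_2-2$ and only scalar endomorphisms. We exclude degenerate behaviour by showing that it would force $T$ onto a smaller variety.

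As in [FWZ], we embed $T$ in the cohomology of the fibration over a line, which has dimension at most $8n+12$. The new step is to move the line. The variable part of this cohomology is a local system $W$ on the Grassmannian with *finite* monodromy. For a fibration of the smallest dimension carrying $T$, we show that $\operatorname{rk}W\ge n-1$, and that $\operatorname{rk}W\le8$ if $n\ge4$.

**Conventions.** Cohomology has rational coefficients. We use freely the Hodge theory of intersection cohomology and nearby cycles [Zu, Sai].

A differential form is *of the first kind* if it is holomorphic on a smooth projective model. This property is preserved by pull-back, trace and descent. If the general fibres of a dominant map are unions of rational varieties, every form of the first kind comes from the base of its Stein factorization.

A *rotation* is a semisimple linear map with eigenvalues $\lambda,\bar\lambda,1,\dots,1$, where $\lambda$ has order 3, 4 or 6. We use the following fact twice.

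**(E)** *A reflection or rotation cannot nontrivially permute direct summands of dimension at least 2.*

Indeed, a cycle of length $c$ gives a fixed space of codimension at least $2(c-1)$, and codimension 2 forces the eigenvalue $-1$ twice.

## 2. Reduction to a minimal system

Let $X\to\mathbb P^{n_X}$ be as in Theorem 1. We may assume $b_2\ge24$. Let $L$ be the pull-back of the hyperplane class. The fibration deforms along with $(X,L)$ [Ma2]. Choose an integral class $h$ of positive square that has type $(1,1)$ on some such deformation. Replace $X$ by a very general deformation on which $L$ and $h$ have type $(1,1)$.

Then $X$ is projective, and $T=\langle L,h\rangle^\perp\subset H^2(X)$ is a simple Hodge structure with
$$h^{2,0}(T)=1,\qquad \operatorname{End}_{\rm Hdg}(T)=\mathbb Q,\qquad t:=\dim T=b_2-2\ge22 .$$
Fix $T$. A 2-form of the first kind has *type $T$* if the smallest rational Hodge structure containing its class is isomorphic to $T$. Since $T$ is simple, nonzero pull-backs, traces and descents of such a form again have type $T$.

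**Lemma 2.1.** *$T$ does not embed in $H^2$ of a smooth projective surface with $p_g=1$. Nor does it embed in $IH^1(C,V_0)$, if $V_0$ is the $H^1$ of a family of elliptic curves over an open subset of a curve $C$ and $h^{2,0}(IH^1(C,V_0))=1$.*

*Proof.* A minimal surface with $p_g=1$ has $b_2=22-8q-K^2\le22$, so its transcendental rank is at most 21. For the second statement, apply this to the associated elliptic surface. ∎

**Definition.** A *system* on $B=\mathbb P^n$, $n\ge1$, is a polarized abelian scheme $a:A\to U$ of relative dimension $n$ over a dense open $U\subset B$, with a 2-form $\sigma$ of type $T$ on $A$, such that:

1. $\sigma$ vanishes on the fibres and $\sigma^n\not\equiv0$;
2. $h^{2,0}(IH^1(\ell,V))=1$ for a general line $\ell\subset B$, where $V=R^1a_*\mathbb Q$.

We take $U=B\setminus\Delta$, where $\Delta$ is the union of the divisors with nontrivial local monodromy. Let $F=V^{1,0}$. Contraction with $\sigma$ gives a generic isomorphism $c:T_U\to F$.

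*The manifold $X$ gives a system on $\mathbb P^{n_X}$.* Let $A$ be the Albanese scheme of the smooth fibres. A multisection $M$ of degree $m$ gives a map $X\dashrightarrow A$, $x\mapsto mx-M$. The trace of the symplectic form under this map has type $T$ and satisfies (1). By [Ma1], the first higher direct image of $\mathcal O_X$ is $\Omega^1_B$. Hence $h^{0,2}(IH^1(\ell,V))=h^1(\Omega^1_B|_\ell)=1$, which is (2).

For any system, $T$ restricts to zero on the fibres and on the zero section, because $\sigma$ does. But $\sigma$ is nonzero on the $(n+1)$-dimensional variety $A|_\ell$. The Leray spectral sequence therefore embeds $T$ in $W_2H^1(\ell\cap U,V)=IH^1(\ell,V)$.

Let $\bar F$ be the extension of $F|_\ell$ dual to the Lie algebra of the Néron model. Then
$$IH^1(\ell,V)^{2,0}=H^0(\ell,\bar F\otimes K_\ell),$$
and the class of $\sigma$ is $c|_{T_\ell}$.

**Lemma 2.2.** *$V$ is absolutely irreducible.*

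*Proof.* Write $V_{\mathbb C}$ as a sum of complex variations of Hodge structure whose local systems are irreducible [De]. By (2), $c$ takes values in one summand $V_1$. So $F\subset V_1$, and any other summand has type $(0,1)$. The conjugate of such a summand is a flat subbundle of $F$. Thus, if $V_{\mathbb C}$ is reducible, it is the sum of the irreducible local systems $V^{1,0}$ and $V^{0,1}$.

If these are isomorphic, (2) gives $\dim IH^1(\ell,V)=4<t$. If not, $\operatorname{End}(V)$ is an imaginary quadratic field of Hodge endomorphisms. By (2) it preserves $T$, contradicting $\operatorname{End}_{\rm Hdg}(T)=\mathbb Q$. ∎

**Lemma 2.3.**

(a) *We have $\deg\bar F=n+1$. The monodromy $\gamma$ around a component of $\Delta$ is of one of two kinds:*

* *multiplicative: $\gamma$ is a transvection;*
* *additive: $\gamma$ is the identity on a subspace of codimension 2, and its remaining eigenvalues $\lambda,\bar\lambda$ have order 2, 3, 4 or 6.*

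(b) *If $n\ge2$ and $\Delta$ contains a hyperplane, there is a system on $\mathbb P^{n-1}$.*

*Proof.* (a) The form $\sigma$ is regular on the Néron model over the generic point of any divisor. So $c$ extends to an injection $T_B|_\ell\to\bar F$. On the other hand,
$$\deg\bar F-n=\chi(\bar F(-2))\le h^0(\bar F(-2))=1.$$
Hence this injection is an isomorphism.

Let $D$ be a component of $\Delta$, and let $A^0_D$ be the identity component of the Néron model over a small open subset of $D$. We have just shown that $\sigma$ is symplectic along the zero section there. Its restriction to the hypersurface $A^0_D$ thus has generic corank one.

This restriction descends to a form $\sigma'$ on the abelian quotient $A'$ of $A_D^0$, because the affine part is rational. So the affine part has dimension one, and $\sigma'$ is generically nondegenerate. The affine part is $\mathbb G_m$ or $\mathbb G_a$, which gives the two kinds of monodromy.

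(b) Suppose $D$ is a hyperplane. Then $\sigma'$ has type $T$ and satisfies (1). It remains to show that $h^{2,0}(IH^1(\ell_0,V'))\le1$ for a general line $\ell_0\subset D$, where $V'$ is the $H^1$ of $A'$.

Put $\ell_0$ in a general pencil of lines in a plane. The unipotent nearby cycles of $IC(V)$ form a mixed Hodge module on $\ell_0$. Its middle cohomology is a summand of the limit of $IH^1(\ell,V)$, so it has $h^{2,0}\le1$.

Its composition factors are those of $IC(V')$, intersection complexes of variations of type $(0,0)$ or $(1,1)$, and skyscrapers. None of these has a $(2,0)$-part in its cohomology outside the middle degree. Thus $h^{2,0}$ of the middle cohomology is additive over the factors, and the inequality follows. ∎

The next lemma and its proof are due to Fu, Wang and Zheng [FWZ, §4]. We include the proof because we need it for all systems.

**Lemma 2.4.** $\dim IH^1(\ell,V)\le 8n+12$.

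*Proof.* Let $m_1$ and $m_2$ be the numbers of multiplicative and additive points on $\ell$. An Euler characteristic count gives $\dim IH^1(\ell,V)=m_1+2m_2-4n$.

Let $d$ be the degree of the Hodge bundle after semistable reduction, divided by the degree of the base change. Each additive point contributes to $\deg\bar F-d$ a positive rational number with denominator at most 6. So $d\le n+1-m_2/6$, and it suffices to prove $m_1\le12d$.

Choose a monodromy-invariant lattice $\Lambda\subset V^\vee$ that is maximal among those on which the polarization is integral. Let $\Lambda^\#$ be its dual. By maximality the exponent $\epsilon$ of $\Lambda^\#/\Lambda$ is squarefree. Choose $J\in M_4(\mathbb Z)$ with $J^tJ=(\epsilon-1)I$. As in Zarhin's trick,
$$\Lambda^8+\{(x,Jx):x\in(\Lambda^\#)^4\}$$
is unimodular. It defines a principally polarized family of Hodge degree $8d$.

At a multiplicative point, $(\gamma-1)x=\pm\frac k\delta\langle v,x\rangle v$. Here $v\in\Lambda$ is primitive, $\langle v,\Lambda\rangle=\delta\mathbb Z$, $\delta\mid\epsilon$, and $k\ge1$. The monodromy quadratic form of the new family is $k$ times the form $\delta^{-1}\sum y_i^2$ on $\delta\mathbb Z^8+\{(y,Jy):y\in\mathbb Z^4\}$.

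This rank 8 lattice is unimodular and represents the coprime integers $\delta$ and $\epsilon/\delta$. It is therefore odd, hence isometric to $\mathbb Z^8$. So the period map meets the boundary $\partial$ of the perfect cone compactification with multiplicity $8k$ at this point. The class $12\lambda_{\rm Hodge}-\partial$ is nef [SB]. Thus $8m_1\le96d$. ∎

**From now on, fix a system with $n$ minimal.** Then $n\le n_X$. Lemma 2.4 gives $n\ge2$, and Lemma 2.3(b) shows that $\Delta$ contains no hyperplane.

## 3. A local system with finite monodromy

Let $\mathbb G$ be the Grassmannian of lines in $B$, and let $\mathbb G^\circ$ be the open set of lines transverse to $\Delta$. Its complement is a union of divisors $D_Z$ of two kinds:

* the lines tangent to a component $Z$ of $\Delta$;
* the lines meeting a component $Z$ of $\operatorname{Sing}\Delta$ of codimension 2 in $B$.

Over $\mathbb G^\circ$ we have an orthogonal decomposition of variations of Hodge structure
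$$IH^1(\ell,V)=I\oplus W_\ell,$$
where $I$ is the monodromy-invariant part. Since $T\subset I$, the variation $W$ has type $(1,1)$, so its monodromy group $G$ is finite. We henceforth give $W$ weight zero. With $r=\operatorname{rk}W$, Lemma 2.4 gives
$$t+r\le8n+12.\tag{3.1}$$
Let $G_0\lhd G$ be generated by all meridians of the divisors $D_Z$ with $Z$ a component of $\Delta$.

For a plane $\Pi\subset B$, let $\Pi^\vee\subset\mathbb G$ be the plane of lines in $\Pi$. For $b\in B$, let $P_b\cong\mathbb P^{n-1}$ be the space of lines through $b$.

For general $\Pi$ and $b$, the monodromy group of $W$ on $\Pi^\vee$ and on $P_b$ is all of $G$. Indeed, it is normal, by the homotopy sequence of the incidence variety. It also contains a meridian of each $D_Z$, and $\mathbb G$ is simply connected.

**Lemma 3.1.** *Let $\Pi$ be a general plane.*

(a) *$W$ is nonzero and absolutely irreducible, and $IH^2(\Pi^\vee,W)\cong I$.*

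(b) *For a general line $m\subset\Pi^\vee$, we have $\dim IH^1(m,W)=2n+\dim IH^1(\Pi^\vee,W)$.*

(c) *The local monodromies of $V$ are transvections or rotations. The meridians generating $G_0$ are reflections or rotations.*

*Proof.* Pull-back and push-forward through the flag variety $\mathrm{Fl}\subset\Pi\times\Pi^\vee$ define the Radon transform. It is an equivalence on perverse sheaves modulo constant ones, with inverse the transform in the other direction [Br].

By Lemma 2.2 and the decomposition theorem, the transform of $IC(V|_\Pi)$ is the sum of the constant sheaf $I[2]$ and an absolutely simple nonconstant perverse sheaf $\mathcal Q$. The generic fibre of $\mathcal Q$ is $W(-1)$. Computing $IH^1$ and $IH^3$ of $V$ on $\mathrm{Fl}$ by both projections gives
$$I=IH^1(\Pi,V),\qquad H^0(\Pi^\vee,\mathcal Q)\cong IH^3(\Pi,V)\cong I(-1).$$

Let $C$ be a component of $\Delta\cap\Pi$. It is not a line. Near a simple tangency, a pencil of lines is given by the function $u+x^2$, where $C=\{u=0\}$. By Thom–Sebastiani, the vanishing cycles of $\mathcal Q$ along the dual curve $C^\vee$ are $\operatorname{im}(\gamma-1)$, with monodromy $-\gamma$.

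Suppose $W=0$. Then $\mathcal Q$ is supported on $C^\vee$, where its generic rank is at most 2. Its stalk at a general tangent line $\ell$ is $H^2(\ell,IC(V)|_\ell)$, with $IC(V)$ placed generically in degree zero. This is the space of coinvariants of $V|_\ell$, twisted by $(-1)$. So $\mathcal Q=IC(V_0)(-1)$ for a family of elliptic curves, and $I\cong IH^1(C^\vee,V_0)$. This contradicts Lemma 2.1.

Thus $\mathcal Q=IC(W)(-1)$, which proves (a). The same computation for the inverse transform proves (b).

Finally, the vanishing cycles of $IC(W)$ along a divisor with meridian $g$ are $\operatorname{im}(g-1)$. As $g$ has finite order, it has no eigenvalue 1 there. Hence $\lambda\ne-1$ in Lemma 2.3, and (c) follows. ∎

Say that a class in $IH^1(\ell,V)$ is *supported in* a disc $\delta\subset\ell$ if it comes from cohomology with supports in $\delta$. Suppose a meridian $g$ braids only the points of $\ell\cap\Delta$ inside $\delta$. Then $\operatorname{im}(g-1)$ is supported in $\delta$, and $g$ fixes the classes supported in a disjoint disc.

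The divisors $D_Z$ of the second kind meet $\Pi^\vee$ in the lines $z^\vee$, for $z\in\operatorname{Sing}(\Delta\cap\Pi)$.

**Lemma 3.2.** *Let $g,g'$ be meridians of distinct lines $z^\vee,z'^\vee$, both taken in a small ball around their intersection point. Then $(g-1)(g'-1)=(g'-1)(g-1)=0$.*

*Proof.* The line through $z$ and $z'$ is not contained in $\Delta$. So nearby lines meet $\Delta$ inside disjoint small discs, one for each intersection point of this line with $\Delta$. The meridian $g$ braids only the disc at $z$, and $g'$ only the disc at $z'$. ∎

A *block decomposition* is a decomposition $W=W_1\oplus\dots\oplus W_k$, with $k\ge2$, into nonzero rational subspaces permuted by $G$. The permutation action is transitive. It defines a normal *block cover* $f:S\to\Pi^\vee$ of degree $k$.

**Lemma 3.3.** *If $G_0$ preserves every block, then $k=2$.*

*Proof.* The cover $f$ is branched only along lines. Suppose that $g$ and $g'$ as in Lemma 3.2 both move a block $W_i$. For $0\ne w\in W_i$, the relation $gg'w-gw-g'w+w=0$ forces $gg'w=-w$ and $gw=-g'w$. So both meridians exchange $W_i$ with the same block.

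Consequently, near any point of a branch line $m$, each nontrivial cycle of its meridian is a full orbit of the local monodromy group. A ramification curve over $m$ is therefore a connected component of $f^{-1}(m)$. But $f^{-1}(m)$ is ample, hence connected. So the meridian of $m$ is a $k$-cycle.

Since $\mathbb A^2$ is simply connected, there is a second branch line. The first paragraph now gives $k=2$. ∎

## 4. The inequality $r\ge n-1$

In this section $n\ge3$ and $b\in B$ is very general.

**Lemma 4.1.** *The abelian variety $A_b$ is simple.*

*Proof.* (Compare [FWZ, Proposition 4.5].) Monodromy acts on $\mathcal E=\operatorname{End}(A_b)_{\mathbb Q}$ through a finite group. It transitively permutes the isotypic summands $U_i\otimes M_i$ of the $\mathcal E_{\mathbb C}$-module $V_{\mathbb C}$, where the $M_i$ are the simple modules.

If $\dim U_i=1$, then $A_b$ has complex multiplication. The family is then isotrivial and $F$ is flat, contrary to Lemma 2.2. So $\dim U_i\ge2$.

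A transvection commutes with $\mathcal E$, because some power of it does. By (E), rotations preserve each summand. So there is only one summand $U_1\otimes M_1$, and a rotation has the form $\alpha\otimes\beta$.

Suppose $\beta$ is not scalar. If $\alpha$ is scalar, some eigenvalue other than 1 is repeated. If it is not, at least $\max(\dim U_1,\dim M_1)\ge3$ eigenvalues differ from 1. Both are impossible. Hence all monodromy commutes with $\mathcal E$, and $\mathcal E=\mathbb Q$. ∎

Let $\tilde{\mathbb G}\to\mathbb G$ be the normal Galois cover with group $G$. For very general $\ell$, the Lefschetz $(1,1)$ theorem identifies the Hodge classes in $IH^1(\ell,V)$ with the Mordell–Weil group of $A|_\ell$, tensored with $\mathbb Q$.

Spread these sections out and multiply by an integer to remove torsion. We obtain a $G$-stable lattice $W_{\mathbb Z}\subset W$ and, for $w\in W_{\mathbb Z}$, rational maps over $B$
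$$\nu_w:\{(x,b):x\in\tilde{\mathbb G},\ b\in\ell_x\}\dashrightarrow A .$$
They are additive in $w$ and satisfy $\nu_{gw}(gx,b)=\nu_w(x,b)$.

The preimage $\tilde P_b\subset\tilde{\mathbb G}$ of $P_b$ is normal and irreducible. Put $\psi_w=\nu_w(\cdot,b):\tilde P_b\dashrightarrow A_b$.

**Lemma 4.2.** *The map $\psi_w$ is a morphism, and it is nonconstant for $w\ne0$.*

*Proof.* Let $\ell$ be any line through $b$. If $A|_\ell$ had a nonzero constant part, it would be isogenous to a constant family by Lemma 4.1. Then $\sigma$ would give a nonzero holomorphic 2-form on $A_b\times\mathbb P^1$ vanishing on the fibres, which is absurd. So $A|_\ell$ has only countably many sections.

Resolve the rational map from $\tilde P_b$ to the Chow variety of a compactification of $A$ that sends $x$ to the section $\nu_w(x,\cdot)$. Each limit cycle consists of rational curves and has degree one over a line through $b$. Over $U$ it is therefore a section.

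By countability, this section is constant on each fibre of the resolution, since these fibres are connected. So is its value at $b$. Hence $\psi_w$ is a morphism.

The $w$ with $\psi_w$ constant span a subrepresentation. If it were all of $W$, the constants would define a $G$-invariant homomorphism $W_{\mathbb Z}\to A_b$. Its values are torsion, so every $\nu_w$ would be torsion, a contradiction. ∎

**Proposition 4.3.** $r\ge n-1$.

*Proof.* We adapt the regularity argument behind Lazarsfeld's Barth-type theorem [La]. Put $P=P_b$ and $N=n-1$. Let $\pi:\hat P\to P$ come from an equivariant resolution of $\tilde P_b$, and set
$$E=(\pi_*\omega_{\hat P/P}\otimes W)^G.$$
This is a torsion-free sheaf of rank $r$. By Kollár vanishing [Ko], $H^i(E\otimes\omega_P(j))=0$ for $i,j>0$.

Duality for the finite map $\tilde P_b\to P$ gives
$$H^i(E^\vee)=(H^i(\tilde P_b,\mathcal O)\otimes W^\vee)^G.$$
Thus $H^0(E^\vee)=0$. Pulling back $H^1(A_b,\mathcal O)$ by the nonconstant morphisms $\psi_w$ shows that $H^1(E^\vee)\ne0$. So there is a locally split, nonsplit extension
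$$0\to\mathcal O_P\to E'\to E\to0 .$$

We have $H^i(E'(-1-i))=0$ for $0<i<N$. This also holds for $i=N$: by Serre duality, $H^N(E\otimes\omega_P)=0$, and the connecting map onto $H^N(\omega_P)$ is nonzero. So $E'(-1)$ is $0$-regular, hence globally generated.

On a suitable modification of $P$, the pull-back of $E'$ modulo torsion is a vector bundle $E''$ of rank $r+1$. Local splitting gives it a nowhere vanishing section, so $c_{r+1}(E'')=0$. Let $\eta$ be the hyperplane class. If $r+1\le N$, global generation gives
$$c_{r+1}(E'')\,\eta^{N-r-1}=\sum_{j=0}^{r+1} c_j(E''(-1))\,\eta^{N-j}\ge1,$$
a contradiction. ∎

## 5. Block decompositions come from surfaces

The form $\nu_w^*\sigma$ is of the first kind on a $\mathbb P^1$-bundle. It therefore comes from a 2-form $\sigma_w$ of the first kind on $\tilde{\mathbb G}$.

Write $\hat\ell\subset\mathbb C^{n+1}$ for the plane of a line $\ell$, and $Q=\mathbb C^{n+1}/\hat\ell$. A tangent vector to $\mathbb G$ is a map $v:\hat\ell\to Q$. It is tangent to $P_b$ exactly when $v(b)=0$, where we choose a vector representing $b$.

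Use $\sigma$ to identify $\operatorname{Lie}A_b$ with $T_b^*B$. For $v$ tangent to $\tilde P_b$, the covector $d\psi_w(v)$ kills $T_b\ell$, and
$$\sigma_w(v,v')=\langle d\psi_w(v),v'(b)\rangle.\tag{5.1}$$
In particular $\sigma_w$ vanishes on each $\tilde P_b$. So it lies in the summand $\bigwedge^2\hat\ell\otimes\operatorname{Sym}^2Q^*$ of $\bigwedge^2(\hat\ell\otimes Q^*)$. We regard it as a quadratic form $q_w$ on $Q$. By (5.1), $q_w$ is linear in $w$, and $q_w:Q\to Q^*$ is the differential of $\psi_w$.

**Proposition 5.1.** *Let $n\ge4$, and let $W=W_1\oplus\dots\oplus W_k$ be a block decomposition. There is an irreducible nondegenerate surface $Y\subset B^\vee$ such that, for general $\Pi$, the block cover factors as $S\to Y\to\Pi^\vee$, the second map being linear projection. In particular $k\ge\deg Y\ge n-1\geq 3$.*

*Proof.* Fix $0\ne w\in W_1\cap W_{\mathbb Z}$. Let $R\subset\tilde{\mathbb G}$ be a prime divisor over some $D_Z$ whose inertia generator $g$ moves $W_1$.

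The divisor $D_Z$ is birational to the variety of triples $(z,\zeta,\ell)$, where $\zeta$ is a hyperplane tangent to $Z$ at $z$ and $z\in\ell\subset\zeta$. This is a $\mathbb P^{n-2}$-bundle over the conormal variety $\Lambda_Z=\{(z,\zeta)\}$.

*Step 1. Suppose $h\in G$ stabilizes $R$ and a component of a general fibre of $R\dashrightarrow\Lambda_Z$. Then $hw\in\pm\langle g\rangle w$.*

We first show that $h$ acts on $M=(g-1)W$ as an element of $\pm\langle g\rangle$. If $Z$ is a divisor, $g$ is a reflection or a rotation. The assertion then holds because $h$ is rational, has finite order and commutes with $g$.

Suppose $Z$ has codimension 2, and fix a general $(z,\zeta)$. The lines through $z$ in $\zeta$ that are not tangent to $Z$ form an affine space $\mathbb A^{n-2}$. In an affine chart of $B$, translate them by $\varepsilon v_0$, where $v_0$ is transverse to $\zeta$. The stabilizer in question is generated by $g$ and by translates of loops in a dense open subset of $\mathbb A^{n-2}$.

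Choose a compact ball in $\mathbb A^{n-2}$ containing these loops. Every limit at $z$ of tangent hyperplanes to $\Delta$ contains $T_zZ$, and none equals $\zeta$. So none contains a line of our family.

It follows that, for small $\varepsilon\ne0$, the translated lines meet $\Delta$ transversally inside a small ball around $z$, and not on its boundary. The resulting marked discs form a trivial family over the compact ball. Hence the translated loops fix all classes supported in these discs. These classes include $M$, which proves the assertion.

After multiplying $h$ by a power of $g$, we have $hw-hgw=\pm(w-gw)$. On each side the two terms lie in different blocks. So $hw=\pm w$ or $hw=\pm gw$.

*Step 2. We have $\dim\psi_w(R\cap\tilde P_b)\le1$.*

Put $\omega=\sigma_w|_R$. Since $g$ acts trivially on $R$, the 4-form $\omega^2$ is invariant under the subgroup of $G$ preserving both $R$ and $\pm\langle g\rangle w$. By Step 1, the quotient of $R$ by this subgroup maps to $\Lambda_Z$ with general fibres that are unions of rational varieties. Therefore
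$$\omega\wedge\iota_{v'}\omega=0\quad\text{for $v'$ tangent to the fibres of }R\dashrightarrow\Lambda_Z.$$

At a general $x\in R$, with $b\in\ell_x$ general, the evaluation map $T_xR\to Q$ at $b$ is surjective. Its kernel $K=T_x(R\cap\tilde P_b)$ is $\omega$-isotropic. Formula (5.1) holds on $R$, since $\nu_w$ is defined in codimension one.

Suppose $d\psi_w|_K$ has rank at least 2. Then $\omega$ has rank at least 4, so wedging with $\omega$ is injective on 1-forms. Hence $\iota_{v'}\omega=0$ for all $v'$ as above. But the values $v'(b)$ fill the hyperplane $\zeta/\hat\ell\subset Q$. By (5.1), $d\psi_w(K)$ annihilates this hyperplane, so it has dimension at most one. This is a contradiction.

*Step 3. The form $q_w$ has rank one.*

Let $S_b=\tilde P_b/\operatorname{Stab}(W_1)$, a cover of $P_b$ of degree $k$. By purity, the preimage $\mathcal R\subset\tilde P_b$ of its non-étale locus is a union of divisors as in Step 2. So $\dim\psi_w(\mathcal R)\le1$.

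Suppose $\dim\psi_w(\tilde P_b)\ge2$. Then $\tilde P_b$ contains a complete curve avoiding $\mathcal R$. If the general fibre of $\psi_w$ has positive dimension, take the curve in such a fibre. Otherwise the image has dimension $n-1\ge3$, and we take it over a general complete intersection curve.

We obtain a complete irreducible curve $C$ in the étale locus of $S_b$. By the Fulton–Hansen connectedness theorem [FH], $C\times_{P_b}S_b$ is connected. The diagonal copy of $C$ is open and closed in it, so $k=1$. This is a contradiction. With Lemma 4.2, we conclude that $\psi_w(\tilde P_b)$ is a curve.

*Step 4. Construction of $Y$.*

The forms $q_w$, for $w\in W_1$, all have rank at most one and depend linearly on $w$. So they are multiples of the square of one linear form on $Q$. Its kernel defines a rational map $\xi:\tilde{\mathbb G}\dashrightarrow B^\vee$ with $\xi(x)\supset\ell_x$, invariant under $\operatorname{Stab}(W_1)$. Let $Y$ be the closure of its image.

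We claim $\dim Y\le2$. Locally choose a frame $p_0,p_1$ of $\hat\ell$ and an equation $\mu$ of $\xi$ such that $\sigma_w=\theta_0\wedge\theta_1$, where $\theta_i=\mu(dp_i)$. Since $\sigma_w$ is closed, its kernel $\mathcal K=\operatorname{Hom}(\hat\ell,\xi/\hat\ell)$ is integrable. So $d\theta_i$ vanishes on $\mathcal K$.

For $v\in\mathcal K$, the form $d\mu(v)$ kills $\hat\ell$. The vanishing of $d\theta_i$ then reads
$$d\mu(v)(v'(p_i))=d\mu(v')(v(p_i))\qquad(v,v'\in\mathcal K).$$
If $v(p_i)=0$, this shows that $d\mu(v)$ vanishes on $\xi$. Such vectors, for $i=0,1$, span $\mathcal K$. Hence $\xi$ is constant along a foliation of codimension 2, proving the claim.

The tangent directions of the curve $\psi_w(\tilde P_b)\subset A_b$ are the covectors $\xi(x)$. They span $T_b^*B$ because $A_b$ is simple. So the span of $Y$ contains the hyperplane $b^\perp$ for very general $b$, and $Y$ is nondegenerate.

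For general $\Pi$, the centre $\Pi^\perp$ has codimension 3 and misses $Y$. The projection $Y\to\Pi^\vee$ is then finite, and it sends $\xi(x)$ to $\xi(x)\cap\Pi=\ell_x$ for $x$ over $\Pi^\vee$. This gives the factorization and shows that $Y$ is a surface. ∎

## 6. The inequality $r\le8$

**Proposition 6.1.** *If $n\ge4$, then $r\le8$.*

The proof occupies this section. Assume that $n\ge4$ and $r\ge9$.

The group $G_0$ is nontrivial and normal, so it has no invariants. Each of its generators acts nontrivially on exactly one irreducible $G_0$-summand of $W_{\mathbb R}$. These summands are therefore pairwise non-isomorphic, and $G$ permutes them. Each is spanned by spaces $(g-1)W$, so it is rational.

If there were $k\ge2$ summands, Lemma 3.3 would give $k=2$ and Proposition 5.1 would give $k\ge3$. So $G_0$ is irreducible on $W_{\mathbb R}$.

Lange and Mikhaîlova classified the finite irreducible real groups generated by elements with fixed space of codimension at most 2 [LM, Theorems 1 and 2]. In dimension $r\ge9$, such a group is one of the following:

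* **(A)** $\mathfrak A_{r+1}$ or $\mathfrak S_{r+1}$ in the standard representation;
* **(B)** a monomial group between the rotation subgroup of the Weyl group of $D_r$ and the Weyl group of $B_r$;
* **(C)** a group transitively permuting a decomposition into planes;
* **(D)** a primitive complex reflection group of rank at least 5, viewed as a real group.

Case (C) is excluded by (E). The groups in (D) contain no real reflections and, by the Shephard–Todd classification, no complex reflections of order greater than 2. So (D) is excluded too.

### Case (A)

The normalizer of $G_0$ is $\{\pm1\}\times\mathfrak S_{r+1}$. Suppose $G\not\subset\mathfrak S_{r+1}$. The resulting double cover of $\Pi^\vee$ is branched along lines only, and along at least two.

Lemma 3.2 then gives permutations $p,p'$ with $(1+p)(1+p')=0$ on $W$. On the permutation representation, every entry of this integer matrix equals $4/(r+1)$. This is impossible.

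So $G\subset\mathfrak S_{r+1}$. By Lemma 3.1(a), the associated cover of $\Pi^\vee$ of degree $r+1$ has $IH^2\cong\mathbb Q(-1)\oplus I$. Its resolution has $p_g=1$ and contains $T$ in its $H^2$. This contradicts Lemma 2.1.

### Case (B)

The coordinate lines are the eigenlines of the largest normal 2-subgroup of $G_0$. So they are rational and form a block decomposition for $G$. The action on them is primitive. Hence the map $S\to Y$ of Proposition 5.1 is birational.

The local system $W$ is induced from a nontrivial sign local system on an open subset of $S$. Let $S'\to S$ be the corresponding normal double cover, with involution $\iota$. Let $\Sigma$ be an equivariant resolution of $S'$, and let $H$ be the pull-back of $\mathcal O_Y(1)$. Then $H^2=2r\ge18$. A superscript minus denotes the anti-invariant part, and $K=K_\Sigma$.

By Lemma 3.1(a), $H^0(K)^-$ is spanned by one form $\tau$, which has type $T$. By Lemma 2.1, $\Sigma$ must also have a nonzero invariant 2-form. So $Y$ is not uniruled. In particular it is not a cone, and it contains only finitely many lines and conics.

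Let $C\subset\Sigma$ be a smooth, nef and big curve defined by an invariant section. Adjunction and Kawamata–Viehweg vanishing give
$$h^0(K+C)^-=1+h^0(K_C)^--h^1(K)^-.\tag{6.1}$$
Lemma 3.1(b) now gives $h^0(K+H)^-=n+1$. As $Y$ is nondegenerate,
$$H^0(K+H)^-=\tau\cdot H^0(B^\vee,\mathcal O(1)).\tag{6.2}$$

**Step 1. The singularities of $S'$ are of type $A_k$.**

Fix $y\in Y$. After blowing up $\Sigma$ equivariantly, the hyperplanes through $y$ have a base point free moving part $H'$. It is big because $Y$ is not a cone. A general member $C'$ is the normalization of the corresponding hyperplane section $C_y\subset S'$. By (6.2), $h^0(K+H')^-$ equals $n$ or $n+1$.

Suppose it equals $n$. We construct a system on the space $\mathbb P^{n-1}$ of these hyperplanes, by the usual construction for curves on a surface (see [DM]). The sum of copies of $\tau$ on a large relative symmetric product of the curves $C'$ descends to the relative Jacobian. There it is a form of type $T$ that vanishes on the fibres. At the curve $\{s=0\}$, its contraction map is $u\mapsto\operatorname{Res}(u\tau/s)$.

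Restrict this form to the abelian subscheme corresponding to the anti-invariant vanishing cohomology of $C'$. Its Hodge bundle is $H^0(K+H')^-/\mathbb Cs\tau$, of rank $n-1$, and the contraction map is an isomorphism onto it. Over a pencil, its $IH^1$ is a subquotient of the anti-invariant $H^2$ of a blow-up of $\Sigma$, so it has $h^{2,0}=1$. We obtain a system on $\mathbb P^{n-1}$, contradicting minimality.

So $h^0(K+H')^-=n+1$. The number $\chi(\mathcal O)^-$ is constant on the flat family of hyperplane sections of $S'$. By (6.1), it is then the same for $C_y$ and $C'$. Hence every anti-invariant function germ on $C'$ descends to $C_y$.

Let $p\in S'$ lie over $y$. If $\iota p\ne p$, this shows that $C_y$, and hence $S'$, is smooth at $p$.

If $\iota p=p$, anti-invariant functions on $C_y$ vanish at $p$, so $\iota$ preserves each branch. An anti-invariant parameter on one branch, extended by zero to the others, is then a function on $C_y$. Thus $(C_y,p)$ is a union of $m$ coordinate axes.

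Its Milnor number is $2\delta-m+1=m-1$ [BG], so its Milnor fibre in $S'$ is a sphere with $m$ holes. The involution preserves each hole. A nontrivial orientation-preserving involution of the sphere has two fixed points, so $m\le2$. Thus $S'$ has a smooth or nodal Cartier divisor through $p$, and it is smooth or of type $A_k$ there.

**Step 2. The surface $\Sigma$ is not of general type.**

Now let $\Sigma$ be the minimal resolution. The curves of $H$-degree zero form chains of $(-2)$-curves, which we call exceptional.

Let $\Theta$ be a non-exceptional component of $\operatorname{div}\tau$, and let $p\in\Theta$ be general. By (6.2), all anti-invariant sections of $K+H$ vanish at $p$. If $\iota p=p$, the invariant sections vanish there too. So either $p$ is a base point of $|K+H|$, or the distinct points $p,\iota p$ are not separated.

Reider's theorem [Re] gives an effective divisor $\Gamma$ through $p$. Since $p$ lies on no exceptional curve, $H\Gamma>0$, and the possibilities are:

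* (i) $H\Gamma=1$ and $\Gamma^2\ge-1$;
* (ii) $H\Gamma=2$, $\Gamma^2=0$, and $\Gamma$ contains the distinct points $p,\iota p$.

As $Y$ has finitely many lines and conics, $\Gamma$ contains $\Theta$. In case (ii) it also contains $\iota\Theta$.

In case (i), $\Gamma=\Theta+\Gamma_0$ with $\Gamma_0$ exceptional, and $\Theta$ maps isomorphically to a line. Intersecting with a hyperplane through the image of a chain shows that $\Theta$ has intersection number at most one with that chain.

If $\Gamma_0$ has coefficients $a_1,\dots,a_k$ on a chain, that chain contributes
$$a_1^2+\sum_i(a_i-a_{i+1})^2+a_k^2\ge2\max_i a_i$$
to $-\Gamma_0^2$. Hence $\Theta^2\ge\Gamma^2\ge-1$. Since $p_g(\Sigma)>0$, the curve $\Theta$ is a $(-1)$-curve.

Suppose only case (i) occurs. Then $K\Theta\le0$ for every component $\Theta$ of $\operatorname{div}\tau$. The pull-back $K_{\min}$ of the canonical class of the minimal model therefore has degree zero on each. So $K_{\min}^2=K_{\min}K=0$.

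Suppose case (ii) occurs. By the Hodge index theorem and $H^2\ge18$, every divisor $D$ with $|HD|\le4$ has $D^2\le0$. Applying this to sums and differences shows that all classes with $HD=2$ and $D^2=0$ are numerically equal.

For an exceptional curve $E$ it gives $|\Gamma E|\le1$. If $\Gamma E=\pm1$, then $\Gamma\pm E$ would be a second such class. So $\Gamma E=0$. As $\Gamma\equiv\iota\Gamma$ and $\Gamma^2=0$, we get $\Gamma\Theta=0$ for every $\Theta$ in case (ii). In particular $\Gamma$ is nef.

For $\Theta$ in case (i), $(\Gamma+\Theta)^2\le0$ also gives $\Gamma\Theta=0$. Thus $\Gamma K=0$, and $K$ is not big.

**Step 3. The contradiction.**

Since $p_g(\Sigma)\ge2$, the surface $\Sigma$ has Kodaira dimension one. The involution preserves its canonical elliptic fibration $\varphi:\Sigma\to C$.

If $\iota$ acts trivially on $C$, it acts on $R^1\varphi_*\mathbb Q$ by $\pm1$. It then acts on $H^0(K)$ by a scalar, whereas both signs occur.

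Otherwise $IH^1(C,R^1\varphi_*\mathbb Q)^-=IH^1(C/\iota,V_0)$ for a weight one variation $V_0$ of rank 2. This Hodge structure contains $T$ and has $h^{2,0}=1$, contradicting Lemma 2.1. Proposition 6.1 is proved. ∎

## 7. Proof of Theorem 1

The minimal system has $2\le n\le n_X$. It satisfies $r\ge n-1$, by Lemma 3.1(a) if $n=2$ and by Proposition 4.3 if $n\ge3$. Proposition 6.1 then gives $n\le9$. By (3.1),
$$b_2(X)=t+2\le8n+14-r\le7n+15\le\min(7n_X+15,\ 78).\qquad∎$$
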